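\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\Z}{\mathbb Z}
\newcommand{\fF}{\mathfrak F}\newcommand{\fv}{\mathfrak v}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\As}{\mathrm{As}}\newcommand{\dX}{\,\mathrm{d}X}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Sw}{Sw}\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{$L$-functions over a fixed finite field with the exact statistics of $U(N)$, $SO(N)$ and $USp(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give unitary, orthogonal and symplectic families of cusp forms on $\GL_n$ over $\F_q(t)$, for any fixed odd $q$, whose $L$-functions have degree $N$ and obey the random matrix model with no error term. The harmonic average of a symmetric polynomial in the inverse zeros equals its Haar average whenever its degree in each variable is less than $n/2$. For fixed $n$ this evaluates all moments of order less than $n/2$, for every admissible $N$. As $n$ grows it gives Katz--Sarnak equidistribution without enlarging the field, level densities of unrestricted support, the Ratios Conjecture at distance $1/N$ from the critical line, and the Alvarez--Snaith asymptotics for moments of the logarithmic derivative.
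\end{abstract}

\section{Introduction}

Alvarez and Snaith \cite{AS}, following Bailey et al.\ \cite{MM}, computed moments of the logarithmic derivative of orthogonal and symplectic characteristic polynomials near the point 1. The interest of such averages comes from the conjecture that families of $L$-functions behave like the classical compact groups, in their zeros \cite{KatzS}, their moments \cite{KS,CFKRS} and their ratios \cite{CFZ}. In this work we exhibit families of each symmetry type for which these conjectures can be proved.

Over function fields, Katz and Sarnak \cite{KatzS} proved equidistribution of Frobenius classes as the size $q$ of the constant field tends to infinity. For fixed $q$, as over number fields \cite{ILS,CLM}, much less is known. In the hyperelliptic family Rudnick \cite{Rud} obtained the one-level density for Fourier support in $(-2,2)$, and Bui, Florea and Keating \cite{BFK} evaluated some ratios with denominators well beyond the mean spacing from the critical line. The homological stability theorems of \cite{BDPW,MPPRW} give the $K^{th}$ moment when $q$ is large in terms of $K$. From them Wang \cite{Wang} deduced the one-level density when $q$ is large in terms of the support, and the Ratios Conjecture for large $q$ with denominators at distance $q^{-\delta}$ from the critical line. He points out that at the scale of the mean spacing even the average of $1/L$ is open for that family. This is the scale of the theorem below, and we know of no earlier orthogonal or symplectic family over a fixed global field for which it has been reached.

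Write $\Lambda_X(u)=\det(I-uX)$, and let $\mathrm dX$ be Haar probability measure.

\begin{theorem}[Alvarez and Snaith \cite{AS}, Theorems 2--4]\label{thmAS}
Let $\alpha=a/M$, where $a>0$ and $a\to0$ as $M\to\infty$. Then
\[
\int_G\Big(\frac{\Lambda_X'}{\Lambda_X}(e^{-\alpha})\Big)^K\dX=(-M)^K(1+O(a))\times
\begin{cases}
2a^{1-K}\frac{(2K-3)!!}{(K-1)!},&G=SO(2M),\ K\ge2,\\[2pt]
\frac23a^{3-K}\frac{(2K-5)!!}{(K-1)!},&G=USp(2M),\ K\ge4,\\[2pt]
a^{-K},&G=SO(2M+1),\ K\ge1.
\end{cases}
\]
\end{theorem}

We now define the families. Fix an odd prime power $q$. Let $n,N\ge2$ and $d=\gcd(n,N)$. Let $\fF(n,N)$ be the set of unitary cuspidal automorphic representations $\pi$ of $\GL_n$ over $\F_q(t)$ which are unramified at all finite places, and for which $\pi_\infty$ is supercuspidal with Swan conductors
\begin{equation}\label{swan}
\Sw(\pi_\infty)=n+N,\qquad \Sw(\pi_\infty\times\tilde\pi_\infty)=(n-1)(n+N).
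\end{equation}
The second condition asks for the largest possible value, and is automatic when $d=1$. By the Riemann Hypothesis \cite{Del,Laf},
\[
L(s,\pi)=\Lambda_{\Theta_\pi}(q^{1/2-s})
\]
for a conjugacy class $\Theta_\pi$ in $U(N)$.

All Euler products are over the finite places. Let $R(\pi\times\tilde\pi)$, $R(\pi,\wedge^2)$ and $R(\pi,\As)$ be the residues at $s=1$ of the Rankin--Selberg, exterior square and Asai $L$-functions, the last taken relative to $\F_q(t)/\F_q(t^2)$. The families, their harmonic weights and the pairs $(n,N)$ which we call \emph{admissible} are as follows.
\begin{center}
\begin{tabular}{|l|l|l|l|}\hline
$G$&members of $\fF_G(n,N)$&weight $\omega_\pi$&admissible if\\\hline
$U(N)$&all $\pi\in\fF(n,N)$&$1/R(\pi\times\tilde\pi)$&always\\
$O(N)$&those with $R(\pi,\wedge^2)\ne0$&$R(\pi,\wedge^2)/R(\pi\times\tilde\pi)$&$n/d$ is even\\
$USp(N)$&those with $R(\pi,\As)\ne0$&$R(\pi,\As)/R(\pi\times\tilde\pi)$&$N/d$ is even\\\hline
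\end{tabular}
\end{center}
The weights are positive, and $\Theta_\pi$ is a class in $G$ (Proposition \ref{fourier}). The last two families are finite. The first is a finite union of circles $\{\pi\otimes|\det|^{i\tau}\}$, over which we integrate with respect to $\mathrm d\tau$. The family for $G=SO(N)$ is the part of $\fF_{O(N)}$ with $\det\Theta_\pi=1$, that is, with root number $(-1)^N$. For a class function $f$, let $\langle f\rangle_G$ be the average of $f(\Theta_\pi)$ over $\fF_G(n,N)$ with weights $\omega_\pi$, normalised so that $\langle1\rangle_G=1$. We always assume that $(n,N)$ is admissible.

Theorem \ref{thm2} is the main result. Section \ref{interp} discusses its meaning and its limits, Section \ref{prelim} collects the results we rely on, and Section \ref{poinc} sets up the Poincar\'e series used in the proof. The three symmetry types are treated in Sections \ref{unit}, \ref{orth} and \ref{symp}. Theorems \ref{thm3}, \ref{thm4} and \ref{thm5} are deduced in Section \ref{apps}.

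\begin{theorem}\label{thm2}
The families for $U(N)$, $O(N)$ and $USp(N)$ are non-empty. Let $f$ and $g$ be symmetric polynomials in the $N$ eigenvalues, of degree less than $n/2$ in each variable. Then
\[
\langle f\bar g\rangle_{U(N)}=\int_{U(N)}f\bar g\dX,\qquad
\langle f\rangle_{O(N)}=\int_{O(N)}f\dX,\qquad
\langle f\rangle_{USp(N)}=\int_{USp(N)}f\dX .
\]
\end{theorem}

In particular, products of fewer than $n/2$ values of $L(s,\pi)$, with arbitrary shifts, have exactly their random matrix averages. For instance, if $n$ is odd and $K<n/2$, then the formula of Keating and Snaith \cite{KS} gives, for every $M\ge1$,
\[
\big\langle L(\tfrac12,\pi)^K\big\rangle_{USp(2M)}=2^{2MK}\prod_{j=1}^M\frac{\Gamma(1+M+j)\,\Gamma(\frac12+K+j)}{\Gamma(\frac12+j)\,\Gamma(1+K+M+j)}.
\]
In the remaining theorems $G$ is any of $U(N)$, $O(N)$, $SO(N)$ and $USp(N)$, we assume $n\ge12$, and $D=\lfloor n/4\rfloor-2$.

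\begin{theorem}\label{thm3}
\begin{enumerate}
\item[(i)] Fix $N$. As $n\to\infty$, $\langle f\rangle_G\to\int_Gf\dX$ for every continuous class function $f$.
\item[(ii)] Let $\phi$ be a Schwartz function on $\mathbb R^r$ whose Fourier transform is supported in $[-D/N,D/N]^r$. For $X$ with eigenangles $\theta_1,\dots,\theta_N$ put
\[
f_\phi(X)=\sum_{j_1,\dots,j_r\ \mathrm{distinct}}\ \sum_{k\in\Z^r}\phi\Big(N\big(\tfrac{\theta_{j_1}}{2\pi}+k_1\big),\dots,N\big(\tfrac{\theta_{j_r}}{2\pi}+k_r\big)\Big).
\]
Then $\langle f_\phi\rangle_G=\int_Gf_\phi\dX$. Hence, if $N\to\infty$ and $n/N\to\infty$, all the Katz--Sarnak level densities hold for every compact Fourier support.
\item[(iii)] Outside a set of weight $O(N/n)$, the order of vanishing of $L(s,\pi)$ at $s=1/2$ is 1 if $G$ is orthogonal and the root number is $-1$, and is 0 otherwise.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm4}
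Let $K\ge1$, $n\ge200K$ and $\gamma>0$, and suppose that $\eta=KNe^{-\gamma n/(9K)}\le1$. Let
\[
\mathcal R(X)=\prod_{k=1}^K\frac{\Lambda_X(u_k)\,\Lambda_{X^*}(u_k')}{\Lambda_X(v_k)\,\Lambda_{X^*}(v_k')},\qquad u_k,u_k'\in\mathbb C,\quad |v_k|,|v_k'|\le e^{-\gamma}.
\]
Then, with an absolute implied constant,
\[
\langle\mathcal R\rangle_G=\int_G\mathcal R\dX+O\Big(\eta\Big(\int_G|\mathcal R|^2\dX\Big)^{1/2}\Big).
\]
\end{theorem}

Both integrals are given by the ratios theorems \cite{CFS,CFZ}. For fixed $K$, $\gamma\gg1/N$ and $n\ge N\log^2N$, the factor $\eta$ is smaller than any power of $1/N$.

\begin{theorem}\label{thm5}
Fix $K\ge1$ and $\varepsilon,A>0$. Suppose that $n\ge N^{1+\varepsilon}$ and $N^{-1-\varepsilon/2}\le\alpha\le1$, and put $\ell(X)=\frac{\Lambda_X'}{\Lambda_X}(e^{-\alpha})$. Then
\[
\langle\ell^K\rangle_G=\int_G\ell^K\dX+O(N^{-A}),\qquad \langle|\ell|^{2K}\rangle_G=\int_G|\ell|^{2K}\dX+O(N^{-A}).
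\]
In particular, the three asymptotic formulae of Theorem \ref{thmAS} hold for the $L$-functions in $\fF_G(n,N)$ whenever $a\to0$ and $a\ge N^{-\varepsilon/2}$.
\end{theorem}

\section{Interpretation of the results}\label{interp}

The orthogonal family consists of self-dual forms of symplectic type, as do the familiar families of elliptic curves. Its weight is $1/L(1,\pi,\mathrm{Sym}^2)$, the usual harmonic weight. The symplectic family consists of forms which are conjugate self-dual under $t\mapsto-t$.

No arithmetic factor appears in the theorems. This is to be expected. If the Satake classes at the places of the affine line were independent and Haar distributed in $U(n)$, then $\tr\Theta_\pi^m$ would have variance exactly $m$ for $m\le n$, because the line has exactly $q^m$ points over $\F_{q^m}$.

The proof exchanges $n$ and $N$. Laumon's Fourier transform sends $\pi$ to a cusp form on $\GL_N$ whose Satake class at the single place $t=0$ is $\Theta_\pi$. It preserves the weights, and it swaps the exterior square with the Asai $L$-function. A question about zeros thus becomes a question about Hecke eigenvalues at one place. Theorem \ref{thm3}(i) becomes a weighted vertical Sato--Tate law in the tradition of Serre \cite{Ser}. (Thorne \cite{Th} gave a different analogue of Serre's theorem for Frobenius eigenvalues on cohomology.) To study moments, low zeros and ratios as $N$ grows we need more, namely a range of exactness which does not shrink with $N$. We obtain it by showing that all non-trivial terms vanish in three relative trace formulae.

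Several ingredients are borrowed. The analysis of relevant Bruhat cells goes back to Friedberg \cite{Fri}. The vanishing of Kloosterman terms in a highly ramified family is used by Blomer \cite{Blo}, and Jana \cite{Jana} exploits the large size of $\GL_n$ families to compute moments. Lemma \ref{kirillov} is a variant of the explicit Whittaker functions in \cite{PS}, proved by the method of Howe vectors.

The results have limits. The moment formulae hold with $n$ fixed and $N\to\infty$, but unrestricted support requires $n/N\to\infty$. All averages carry harmonic weights. Nothing is proved here about quadratic Dirichlet $L$-functions or about number fields.

\section{Preliminaries}\label{prelim}

Let $F=\F_q(t)$, with adeles $\A$, and let $\sigma$ be the automorphism $t\mapsto-t$. Fix a non-trivial additive character $\psi_0$ of $\F_q$, and put $\psi(x)=\psi_0(\sum\mathrm{Tr}\,\mathrm{Res}(x\,\mathrm dt))$ for $x\in\A$. This character is unramified at finite places. On $F_\infty$, where $|t|=q$, it is trivial on $|x|\le q^{-2}$ but not on $|x|\le q^{-1}$. It is also trivial on $\sigma$-fixed adeles. Let $z$ be the idele equal to $t^4$ at $\infty$ and to 1 elsewhere.

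\subsection{The Fourier transform}

By Lafforgue's theorem \cite{Laf}, unitary cuspidal $\pi$ unramified at finite places correspond bijectively to irreducible lisse Weil sheaves $\cF$ of weight zero on the affine line. The bijection is compatible with the local Langlands correspondence at $\infty$. Let $T_m(x)$ be the trace of Frobenius on $\cF$ at $x\in\F_Q$, where $Q=q^m$. The coefficients of $q^{-ms}/m$ in the logarithms of $L(s,\pi\times\tilde\pi)$, $L(s,\pi,\wedge^2)$ and $L(s,\pi,\As)$ are, respectively,
\begin{equation}\label{coeffs}
\sum_{x\in\F_Q}|T_m(x)|^2,\qquad
\frac12\sum_{x\in\F_Q}\big(T_m(x)^2-T_{2m}(x)\big),\qquad
\frac12\sum_{x\in\F_Q}T_m(x)T_m(-x)+\frac12\sum_{x^Q=-x}T_{2m}(x).
\end{equation}
The Euler factor of the Asai function at $t=0$ is therefore that of the symmetric square.

\begin{prop}\label{fourier}
There is a bijection $\pi\mapsto\Pi$ from $\fF(n,N)$ to $\fF(N,n)$, commuting with twists by $|\det|^{i\tau}$, such that $\Theta_\pi$ is the Satake class $A_\Pi$ of $\Pi$ at $t=0$ and
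\begin{equation}\label{swap}
L(s,\pi\times\tilde\pi)=L(s,\Pi\times\tilde\Pi),\qquad L(s,\pi,\As)=L(s,\Pi,\wedge^2),\qquad L(s,\pi,\wedge^2)=L(s,\Pi,\As).
\end{equation}
If $\pi\in\fF_G(n,N)$ with $G=O(N)$ or $USp(N)$, then $\Theta_\pi\in G$, $\omega_\pi>0$, and the central character of $\Pi$ is trivial on $z$.
\end{prop}

\begin{proof}
The sheaf $\cF$ is irreducible at $\infty$, with the single slope $(n+N)/n>1$. Let $\cG$ be its Fourier transform, whose stalk at $y$ is $H^1_c(\cF\otimes\cL_{\psi_0(xy)})(1/2)$. By Laumon \cite[\S\S1.2, 2.3, 2.4]{Lau}, $\cG$ is lisse of rank $N$ and is irreducible at $\infty$ with slope $(n+N)/N$. Transforming twice returns $\sigma^*\cF$. By Deligne \cite{Del}, $\cG$ is pure of weight zero. Let $\Pi$ correspond to $\cG$. The trace formula for $L(s,\pi)$ shows that $\Theta_\pi$ is Frobenius on the stalk $\cG_0$.

The traces of $\cG$ are $\hat T_m(y)=-Q^{-1/2}\sum_xT_m(x)\psi_0(\mathrm{Tr}\,xy)$. Orthogonality of additive characters, with $y$ running over $\F_Q$, gives
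\[
\sum_y|\hat T_m(y)|^2=\sum_x|T_m(x)|^2,\quad \sum_y\hat T_m(y)^2=\sum_xT_m(x)T_m(-x),\quad \sum_y\hat T_{2m}(y)=-\sum_{x^Q=-x}T_{2m}(x).
\]
By \eqref{coeffs} this proves the first two identities in \eqref{swap}. The third is the second applied to $\Pi$.

By the Euler characteristic formula, $L(s,\pi\times\tilde\pi)$ has degree $\Sw(\pi_\infty\times\tilde\pi_\infty)-n^2$ as a rational function of $q^{-s}$. The second condition in \eqref{swan} says that this degree is $nN-n-N$. As this is symmetric in $n$ and $N$, we have $\Pi\in\fF(N,n)$, and the map is a bijection.

By Deligne's bounds, an exterior square $L$-function has a pole at $s=1$ exactly when the sheaf carries an invariant alternating form. If $R(\pi,\As)\ne0$, then $\cG$ carries such a form, so $\Theta_\pi\in USp(N)$ and $\det\cG$ is trivial. If $R(\pi,\wedge^2)\ne0$, then $\cF$ carries one, and the cup product gives an invariant symmetric form on $\cG_0$. In this case $\cG^\vee\cong\sigma^*\cG$, so the central character of $\Pi$ is trivial on norms $xx^\sigma$, and $z$ is a norm. In both cases the relevant exterior square has real coefficients \eqref{coeffs}, so its residue is positive.
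\end{proof}

From now until Section \ref{apps} we work on $\GL_N$, with the representations $\Pi$.

\subsection{The component at infinity}

Matrices act on row vectors, $e_1,\dots,e_N$ is the standard basis, and $E_{ij}$ are the matrix units. Let $V=1+\fv$ be the upper unitriangular group, $B^-$ the lower triangular group, and $P$ the stabiliser of $e_N$. Put $\chi(X)=\sum_iX_{i,i+1}$, and write $\psi(u)=\psi(\chi(u))$ for $u\in V$.

Let $\nu=n/N$, $n'=n/d$ and $N'=N/d$. On $F_\infty^N$ we use the norm
\[
\|v\|=\max_i|v_i|\,q^{w_i},\qquad w_i=(N-i)\nu,
\]
with operator norm $\|X\|=\max|X_{ij}|q^{w_j-w_i}$. Define
\[
I=\{\kappa:\|\kappa-1\|<1\},\qquad J=\{\kappa:\|\kappa-1\|\le q^{-1-\nu}\}.
\]
Let $c(Y)=Y^d-c_1Y^{d-1}-\dots-c_d\in\F_q[Y]$ be irreducible, with $c_d\neq0$. Define $\beta$ by $e_{i+1}\beta=e_i$ and $e_1\beta=\sum_jc_jt^{jn'}e_{jN'}$. It multiplies all norms by $q^\nu$, and
\begin{equation}\label{theta}
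\theta_c(1+X)=\psi(\tr\beta X)=\psi\Big(\chi(X)+\sum_{j=1}^dc_jt^{jn'}X_{jN',1}\Big)
\end{equation}
is a character of $J$. It is normalised by $I$ and agrees with $\psi$ on $V\cap J$. The element $\beta$ is minimal of degree $N$ in the sense of \cite{BK}. So is any $\beta'$ with $\|\beta'-\beta\|<q^\nu$. This implies that $F_\infty[\beta']$ is a field of degree $N$, each non-zero element of which multiplies all norms by a constant.

\begin{prop}[\cite{Car,BK,BHK}]\label{types}
An irreducible representation $\Pi_\infty$ of $\GL_N(F_\infty)$ contains some $\theta_c$ if and only if it is supercuspidal with $\Sw(\Pi_\infty)=n+N$ and $\Sw(\Pi_\infty\times\tilde\Pi_\infty)=(N-1)(n+N)$. The polynomial $c$ is then unique.
\end{prop}

To match this with the references, recall that a supercuspidal representation with Swan conductor $n+N$ has depth $1+\nu$. It contains a simple stratum built from successive approximations, of degrees $d_1\mid d_2\mid\cdots\mid N$ and depths $1+\nu=r_1>r_2>\cdots$. The conductor formula of \cite{BHK} (see also \cite[\S4]{BH}) reads
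\[
\Sw(\Pi_\infty\times\tilde\Pi_\infty)=N^2\sum_ir_i\Big(\frac1{d_{i-1}}-\frac1{d_i}\Big),\qquad d_0=1.
\]
This is at most $(N-1)(n+N)$, with equality exactly when $d_1=N$. Equality is automatic if $d=1$. When it holds, the leading element of the stratum is minimal of degree $N$, and in a cyclic basis it gives \eqref{theta}, with $c$ the characteristic polynomial of the stratum.

Thus $\fF(N,n)$ is a disjoint union of subfamilies indexed by $c$. \emph{It suffices to prove Theorem \ref{thm2} for each of them}, so we fix $c$ and write $\theta=\theta_c$.

\subsection{Two periods}

To $G=O(N)$ and $G=USp(N)$ we attach a subgroup $S$ of $\GL_N$, a character $\xi$ of $S$ and a representation $r$.
\begin{itemize}
\item For $G=O(N)$: $S$ is $\GL_N$ over $\F_q(t^2)$, $\xi=1$ and $r=\As$.
\item For $G=USp(N)$: $S$ is the centraliser of $T=\sum_iE_{2i-1,2i}$, which is the Shalika subgroup. We identify it with $\GL_{N/2}(F[\epsilon])$, where $\epsilon=T$ and $\epsilon^2=0$. We put $\xi(h_0+\epsilon h_1)=\psi(\tr h_0^{-1}h_1)$ and $r=\wedge^2$.
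\end{itemize}
Write $S_F$, $S_\A$ and $S_\infty$ for the rational, adelic and local points. In both cases $\xi=\psi$ on $V\cap S$. For a $z$-invariant cusp form $\varphi$, and for a function $W$ with $W(ug)=\psi(u)W(g)$, set
\[
\cL(\varphi)=\int_{z^\Z S_F\backslash S_\A}\varphi\,\bar\xi\,\mathrm dh,\qquad Z(W)=\int_{(V\cap S)_\A\backslash S_\A}W\bar\xi\,\mathrm dh .
\]
Let $W_\varphi$ denote the Whittaker function of $\varphi$.

\begin{prop}[Flicker \cite{Fl}, Jacquet and Shalika \cite{JS2}; see \cite{Jo} for odd characteristic]\label{periods}
Let $\Phi\ge0$ be a non-zero Schwartz function on the adelic vector space spanned by the last rows of $S$. The integral $Z\big(W_\varphi(h)\Phi(e_Nh)|\det h|^{s/2}\big)$ converges for large $\mathrm{Re}\,s$ and continues meromorphically. Its residue at $s=1$ is $\cL(\varphi)$ times a non-zero constant independent of $\varphi$. At a finite place, with $W_\varphi$ normalised spherical and $\Phi$ the indicator of the integral vectors, the local integral is the Euler factor of $L(s,\Pi,r)$.
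\end{prop}

We use Shintani's formula \cite{Shi}: the normalised spherical Whittaker function at $t=0$ has the value $\delta^{1/2}(t^\lambda)s_\lambda(A_\Pi)$ at $t^\lambda=\mathrm{diag}(t^{\lambda_i})$. Here $s_\lambda$ is the Schur polynomial and $\delta$ is the modular character. The place $t=0$ is ramified over $\F_q(t^2)$, but the last assertion of Proposition \ref{periods} holds there too. Indeed, the Iwasawa decomposition of $S$ gives $\sum_\mu s_{2\mu}(A_\Pi)q^{-s|\mu|}$, which is the symmetric square factor. In both cases Littlewood's identities \cite[I.5, VII]{Mac} show that the Euler factor at $t=0$ is
\begin{equation}\label{littlewood}
\sum_\lambda m_\lambda\,s_\lambda(A_\Pi)\,q^{-s|\lambda|/2},\qquad m_\lambda=\int_Gs_\lambda\dX .
\end{equation}
Here $m_\lambda$ is the indicator that all rows (for $O(N)$) or all columns (for $USp(N)$) of $\lambda$ have even length.

\section{Definition and properties of the Poincar\'e series $\cP_\lambda$}\label{poinc}

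Let $\cK=J\times\prod_{x\ne\infty}\GL_N(\mathcal O_x)$, and extend $\theta$ trivially on the finite part. For a partition $\lambda$ with at most $N$ parts, regard $t^\lambda$ as an adelic matrix supported at the place 0. Let $W_\lambda$ be the function supported on $V(\A)t^\lambda\cK$ with
\[
W_\lambda(ut^\lambda\kappa)=\delta^{1/2}(t^\lambda)\psi(u)\theta(\kappa).
\]
Its norm in $L^2(V(\A)\backslash\GL_N(\A))$ does not depend on $\lambda$. Define
\[
\cP_\lambda(g)=\sum_{j\in\Z}\ \sum_{\gamma\in V(F)\backslash\GL_N(F)}W_\lambda(z^j\gamma g).
\]
This is compactly supported modulo $z^\Z\GL_N(F)$, as is the same sum of absolute values. That justifies the unfoldings below. The letter $C$ will denote constants which are independent of $\lambda$ and $\Pi$.

The first lemma shows that the place $\infty$ contributes the same factor for every member of the family.

\begin{lemma}\label{kirillov}
If $\Pi_\infty$ contains $\theta$, then its Whittaker model contains a right $(J,\theta)$-equivariant function $W_\Pi$ with $W_\Pi(1)=1$ whose restriction to $P$ is supported on $V(P\cap J)$. In particular, $W_\Pi|_P$ does not depend on $\Pi$.
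\end{lemma}

\begin{proof}
Take a $(J,\theta)$-equivariant $W$ and a point $g$ with $W(g)\ne0$. We first arrange that $g=1$. The characters $X\mapsto\psi(\tr\beta X)$ and $X\mapsto\psi(\tr g^{-1}\beta gX)$ agree on $(J-1)\cap g^{-1}\fv g$. The annihilator of $J-1$ is $\{\|Y\|<q^\nu\}$, and that of $\fv$ is the space of upper triangular matrices. So there is $\beta'$ with $\|\beta'-\beta\|<q^\nu$ such that $g\beta'g^{-1}-\beta$ is upper triangular.

The vectors $e_N(g\beta'g^{-1})^{N-i}$ are then the rows of some $u\in V$, and so the rows of $ug$ are $e_Ng\beta'^{\,N-i}$. The vectors $e_N\beta'^{\,N-i}$ are the rows of some $g_0\in I$. Hence $e_Ng=e_N\zeta$ for a non-zero $\zeta\in F_\infty[\beta']$, and $ug=g_0\zeta$. Now $\zeta$ normalises $J$ and commutes with $\beta'$, which also defines $\theta$. So $ug$ normalises $(J,\theta)$, and the right translate of $W$ by $ug$ is equivariant and non-zero at 1.

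Next, average the right translates of this function against $\bar\psi$ over $V\cap I$. The value at 1 is unchanged. After scaling we obtain $W_\Pi$, with $W_\Pi(1)=1$, which is right equivariant under both $(J,\theta)$ and $(V\cap I,\psi)$.

Suppose that $W_\Pi(p)\ne0$, where $p$ lies in the upper left $\GL_j$ and $1\le j<N$. Translate by the elements of $V\cap I$ supported in column $j+1$. This shows that $y=e_jp-e_j$ satisfies $\psi(\sum_{i\le j}y_ix_i)=1$ whenever $|x_i|<q^{w_i-w_{j+1}}$ for all $i$. Therefore
\[
|y_i|\le q^{-1-w_i+w_{j+1}}=q^{-1-\nu+w_j-w_i}.
\]
The matrix $\kappa$ obtained from the identity by adding $y$ to row $j$ thus lies in $P\cap J$, and $p\kappa^{-1}\in V\cdot\GL_{j-1}$. Since $P=V\cdot\GL_{N-1}$, descending induction on $j$ completes the proof.
\end{proof}

Let $\varphi_\Pi\in\Pi$ be the cusp form whose Whittaker function is $W_\Pi$ at $\infty$ and is normalised spherical elsewhere.

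\begin{prop}\label{spectral}
We have $\|\varphi_\Pi\|^2=C\,R(\Pi\times\tilde\Pi)$ and
\[
\cP_\lambda=C\sum_\Pi\frac{\overline{s_\lambda(A_\Pi)}}{R(\Pi\times\tilde\Pi)}\,\varphi_\Pi ,
\]
with positive constants. The sum is over the finitely many $\Pi\in\fF(N,n)$ which contain $\theta$ and have central character trivial on $z$.
\end{prop}

\begin{proof}
Every irreducible representation containing $\theta$ is supercuspidal. So the representation of $\GL_N(F_\infty)$ generated by $\cP_\lambda$ has no non-zero proper Jacquet module, and $\cP_\lambda$ is a cusp form. The $z$-invariant, $(\cK,\theta)$-equivariant cusp forms make up a finite-dimensional space \cite{Har}. By multiplicity one and Proposition \ref{types}, it is the orthogonal sum of its intersections with the stated $\Pi$.

For $\varphi\in\Pi$ in this space, unfolding and Shintani's formula give
\[
(\cP_\lambda,\varphi)=C\,\overline{s_\lambda(A_\Pi)}\,\overline{W_\varphi(1)}.
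\]
The Rankin--Selberg formula \cite[\S4]{JS1} and Lemma \ref{kirillov} give
\[
(\varphi_\Pi,\varphi)=C\,R(\Pi\times\tilde\Pi)\int_{V\backslash P(F_\infty)}W_\Pi\overline{W_{\varphi}}=C\,R(\Pi\times\tilde\Pi)\,\overline{W_\varphi(1)} .
\]
Comparing the two proves the proposition.
\end{proof}

The geometric side is controlled by heights. For $g\in\GL_N(\A)$ and $0\ne v\in F^N$, put
\[
\hgt_g(v)=\sum_x\log_q\|vg_x\|_x,
\]
using the maximum norm at finite places and the weighted norm at $\infty$. This is unchanged if $v$ is multiplied by a scalar.

\begin{lemma}\label{height}
Let $g\in V(\A)t^\lambda\cK$ with $\lambda_1<n/2$. Then $\hgt_g(e_N)\le0$, while $\hgt_g(e_j)>0$ for $j\le N/2$.
\end{lemma}

\begin{proof}
The group $\cK$ acts by isometries, so we may take $g=ut^\lambda$. The $j^{th}$ coordinate of $e_jg$ shows that $\hgt_g(e_j)\ge w_j-\lambda_j$, with equality for $j=N$. Finally, $w_N=0$, and $w_j\ge n/2$ for $j\le N/2$.
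\end{proof}

The bound $n/2$ here is independent of $N$, and this is the source of the range in Theorem \ref{thm2}.

\begin{lemma}\label{rigid}
Let $\lambda_1,\mu_1<n/2$ and $\gamma\in\GL_N(F)$. Suppose that
\begin{enumerate}
\item[(a)] $\chi(\gamma X\gamma^{-1})=\chi(X)$ for all $X\in\fv\cap\gamma^{-1}\fv\gamma$;
\item[(b)] there is $g\in V(\A)t^\mu\cK$ with $\gamma g\in V(\A)t^\lambda\cK$.
\end{enumerate}
Then $\gamma\in V(F)$ and $\lambda=\mu$.
\end{lemma}

\begin{proof}
Both hypotheses depend only on the double coset $V(F)\gamma V(F)$. By the Bruhat decomposition we may assume that $e_i\gamma\in F^\times e_{\rho(i)}$ for a permutation $\rho$. Put $j=\rho(N)$ and $j'=\rho^{-1}(N)$. We have $\hgt_g(e_j)=\hgt_{\gamma g}(e_N)\le0$ and $\hgt_{\gamma g}(e_{j'})=\hgt_g(e_N)\le0$. So Lemma \ref{height} gives $j,j'>N/2$.

We claim that $\rho(N-l)=j-l$ for $0\le l<j$. Suppose this holds up to some $l<j-1$, and let $i=\rho^{-1}(j-l-1)$, so that $i<N-l$. Take $X=E_{j-l-1,j-l}$. Then $\gamma X\gamma^{-1}$ is a multiple of $E_{i,N-l}$, which lies in $\fv$. As $\chi(X)=1$, hypothesis (a) forces $i=N-l-1$. This proves the claim.

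If $j<N$, the claim gives $j'\le N-j<N/2$, a contradiction. So $\rho$ is the identity, and (a) applied to the $E_{i,i+1}$ shows that $\gamma$ is a scalar. Comparing last rows in (b), this scalar is a unit at every finite place other than 0 and is congruent to 1 at $\infty$. Hence it is 1, and $\lambda=\mu$ by the Iwasawa decomposition.
\end{proof}

The next proposition reduces the orthogonal and symplectic cases to a vanishing statement. Unfolding gives
\begin{equation}\label{orbits}
\cL(\cP_\lambda)=\sum_{\gamma\in V(F)\backslash\GL_N(F)/S_F}\mathcal I(\gamma),\qquad
\mathcal I(\gamma)=\int_{S_{\gamma,F}\backslash S_\A}W_\lambda(\gamma h)\bar\xi(h)\,\mathrm dh,
\end{equation}
where $S_\gamma=S\cap\gamma^{-1}V\gamma$. Integrating first over $S_{\gamma,F}\backslash S_{\gamma,\A}$, we see that $\mathcal I(\gamma)=0$ unless
\begin{equation}\label{relevant}
\psi(\gamma h\gamma^{-1})=\xi(h)\qquad\text{for all }h\in S_{\gamma,\A}.
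\end{equation}

\begin{prop}\label{reduce}
Let $G=O(N)$ or $USp(N)$. Suppose that, whenever $\lambda_1<n/2$, only the trivial double coset contributes to \eqref{orbits}. Then Theorem \ref{thm2} holds for $G$.
\end{prop}

\begin{proof}
We first compute the spectral side. Choose a compact open subgroup $S_0\subset S_\infty\cap J$ on which $\theta$ and $\xi$ are trivial. Apply Proposition \ref{periods} to $\varphi_\Pi$, taking $\Phi$ to be the indicator of $e_NS_0$ at $\infty$ and of the integral vectors elsewhere. The integrand at $\infty$ is supported on $(S_\infty\cap P)S_0$ and is determined by $W_\Pi|_P$. By Lemma \ref{kirillov}, the local integral depends on neither $\Pi$ nor $s$. Hence $\cL(\varphi_\Pi)=C\,R(\Pi,r)$. Propositions \ref{spectral} and \ref{fourier} now give
\begin{equation}\label{specside}
\cL(\cP_\lambda)=C\sum_\pi\omega_\pi\,\overline{s_\lambda(\Theta_\pi)},
\end{equation}
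where the sum is over the members of $\fF_G(n,N)$ belonging to $c$.

On the geometric side, $\mathcal I(1)=Z(W_\lambda)$ is a product of local integrals. At the place 0, the spherical Whittaker function times $\Phi(e_Nh)$ equals $\sum_\lambda s_\lambda(A_\Pi)W_{\lambda,0}$, where $W_{\lambda,0}$ is the local component of $W_\lambda$. Compare this with \eqref{littlewood}. Since Schur polynomials are linearly independent, the local integral of $W_{\lambda,0}$ is $m_\lambda$. At the other finite places, the same comparison of constant terms gives 1.

At $\infty$ the support of $W_\lambda$ is $VJ=V(J\cap B^-)$. We claim that if $h\in S_\infty$ factors as $ub$ with $u\in V$ and $b\in B^-$, then $u,b\in S_\infty$.

In the orthogonal case this follows from the uniqueness of the factorisation. In the symplectic case, the lower right minors of $h=h_0+\epsilon h_1$ of even size are the squares of the lower right minors of $h_0$. So $h_0=u_0b_0$, with $u_0$ upper unitriangular and $b_0$ lower triangular. Write $u_0^{-1}hb_0^{-1}=1+\epsilon(Y^++Y^-)$, with $Y^+$ upper triangular and $Y^-$ strictly lower triangular. Then $u=u_0(1+\epsilon Y^+)$ and $b=(1+\epsilon Y^-)b_0$, which proves the claim. It also shows that $\xi(b)=1$.

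For $b=1+X\in S_\infty\cap J\cap B^-$, formula \eqref{theta} gives $\theta(b)=\psi(\sum_jc_jt^{jn'}X_{jN',1})$. Here we use admissibility. In the orthogonal case $n'$ is even, so the argument of $\psi$ is $\sigma$-fixed. In the symplectic case $N'$ is even, and $X_{jN',1}=0$ because $S$ preserves the span of the $e_{2i}$. In both cases $\theta(b)=1$. The integrand at $\infty$ is therefore the indicator of a non-empty compact open subset of $(V\cap S)_\infty\backslash S_\infty$.

We conclude that $\cL(\cP_\lambda)=C'm_\lambda$ with $C'>0$. Taking $\lambda=0$ shows that the sum in \eqref{specside} is non-empty and that $C\ne0$. Dividing by this case shows that $s_\lambda$ has average $m_\lambda$. The $s_\lambda$ with $\lambda_1<n/2$ span the polynomials in Theorem \ref{thm2}.
\end{proof}

\section{The unitary case}\label{unit}

Let $\lambda_1,\mu_1<n/2$. We must show that $\langle\bar s_\lambda s_\mu\rangle_{U(N)}$ is 1 if $\lambda=\mu$ and is 0 otherwise.

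Twisting multiplies $\Theta_\pi$ by $q^{-i\tau}$ and preserves $\omega_\pi$, so the average vanishes if $|\lambda|\ne|\mu|$. If $|\lambda|=|\mu|$, the integrand is constant on each circle of twists. The $\Pi$ with central character trivial on $z$ are equally spaced in $\tau$, with the same spacing on every circle. So, by Proposition \ref{spectral}, the unnormalised average over the subfamily belonging to $c$ is a fixed positive multiple of $(\cP_\lambda,\cP_\mu)$.

When we unfold this inner product, comparing determinants removes the terms with $j\ne0$. This leaves
\[
(\cP_\lambda,\cP_\mu)=\sum_{\gamma\in V(F)\backslash\GL_N(F)/V(F)}\int_{V_\gamma(F)\backslash\GL_N(\A)}W_\lambda(\gamma g)\overline{W_\mu(g)}\,\mathrm dg,\qquad V_\gamma=V\cap\gamma^{-1}V\gamma .
\]
Integration over $V_\gamma(F)\backslash V_\gamma(\A)$ kills a term unless hypothesis (a) of Lemma \ref{rigid} holds. The integrand is zero unless hypothesis (b) holds. So only $\gamma=1$ with $\lambda=\mu$ survives. It contributes $\|W_\lambda\|^2$, which is positive and independent of $\lambda$. This proves Theorem \ref{thm2} for $U(N)$. \qed

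\section{The orthogonal case}\label{orth}

Let $\lambda_1<n/2$ and suppose that $\mathcal I(\gamma)\ne0$. We apply Lemma \ref{rigid} to $\gamma_1=\gamma(\gamma^\sigma)^{-1}$.

The space $\mathfrak n=\gamma^{-1}\fv\gamma\cap(\gamma^\sigma)^{-1}\fv\gamma^\sigma$ is $\sigma$-stable. It is therefore spanned over $F$ by its set $\mathfrak n^+$ of fixed points, and $S_{\gamma,F}=1+\mathfrak n^+$. Let $X\in\mathfrak n^+$ and $x=\chi(\gamma X\gamma^{-1})$. By \eqref{relevant}, $\psi(xy)=1$ for every $\sigma$-fixed adele $y$. Since $\psi$ is trivial on $\sigma$-fixed adeles, it is non-trivial on $t$ times them. It follows that $x=x^\sigma$, that is,
\[
\chi(\gamma X\gamma^{-1})=\chi\big(\gamma^\sigma X(\gamma^\sigma)^{-1}\big).
\]
By linearity this holds for all $X\in\mathfrak n$. This is hypothesis (a) for $\gamma_1$.

There is also some $h\in S_\A$ with $\gamma h\in V(\A)t^\lambda\cK$. That set is $\sigma$-stable, so it contains $g=\gamma^\sigma h$ as well as $\gamma_1g=\gamma h$. This is hypothesis (b), with $\mu=\lambda$.

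Hence $\gamma_1\in V(F)$. As $\gamma_1\gamma_1^\sigma=1$ and $V$ has trivial Galois cohomology, $\gamma_1=u(u^\sigma)^{-1}$ for some $u\in V(F)$. Then $u^{-1}\gamma$ is $\sigma$-fixed, so $\gamma\in V(F)S_F$. Proposition \ref{reduce} now gives Theorem \ref{thm2} for $O(N)$. \qed

\section{The symplectic case}\label{symp}

Let $\lambda_1<n/2$ and suppose that $\mathcal I(\gamma)\ne0$. The double coset of $\gamma$ is determined by the $V(F)$-conjugacy class of $T'=\gamma T\gamma^{-1}$. We must show that this class contains $T$.

\emph{A normal form.} Let $Y$ be the kernel of $T'$, which is also its image. The standard flag induces flags on $Y$ and on $F^N/Y$, and $T'$ identifies these two spaces. Choose a basis of $Y$ adapted to both flags, and lift the corresponding basis of $F^N/Y$ compatibly with the standard flag. After scaling and ordering, the resulting $N$ vectors are the rows of an element of $V(F)$.

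Changing $\gamma$ on the left by this element, we may assume the following. There are a partition $\{1,\dots,N\}=\mathcal A\sqcup\mathcal B$, a bijection $i\mapsto i^*$ from $\mathcal A$ to $\mathcal B$, and scalars $b_i\in F^\times$, such that
\[
e_iT'=b_ie_{i^*}\quad(i\in\mathcal A),\qquad e_jT'=0\quad(j\in\mathcal B).
\]
We call $i\in\mathcal A$ and its partner $i^*$ \emph{regular} if $i^*=i+1$.

\emph{Consequences of \eqref{relevant}.} The following matrices have square zero and commute with $T'$:
\[
E_{ij}\quad(i\in\mathcal A,\ j\in\mathcal B),\qquad Y_{ik}=E_{ik}+\frac{b_k}{b_i}E_{i^*k^*}\quad(i\ne k\text{ in }\mathcal A).
\]
If $X$ is one of them and $x\in\A$, then $\xi(1+x\gamma^{-1}X\gamma)$ equals $\psi(x/b_i)$ for $X=E_{ii^*}$, and equals 1 otherwise. When $X\in\fv$, condition \eqref{relevant} says that this is $\psi(x\chi(X))$. We deduce:
\begin{enumerate}
\item[(1)] if $i<i^*$, then $i$ is regular and $b_i=1$;
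\item[(2)] if $i\in\mathcal A$ and $i+1\in\mathcal B$, then $i$ is regular;
\item[(3)] if $i<k$ and $i^*<k^*$, then $\chi(Y_{ik})=0$.
\end{enumerate}

Suppose that some $i\in\mathcal A$ is irregular. Then $i^*<i$ by (1). If $i<N$, then $k=i+1$ lies in $\mathcal A$ by (2). If $k$ were regular, we would have $k^*-i^*\ge3$ and so $\chi(Y_{ik})=1$, contradicting (3). So $i+1$ is an irregular element of $\mathcal A$. By induction, so is $N$.

Now take any irregular $k\in\mathcal A$ with $k^*>1$. By (2), $k^*-1$ lies in $\mathcal B$, say $k^*-1=i^*$. If $i$ were regular, we would have $k-i\ge3$ and so $\chi(Y_{ik})=b_k/b_i\ne0$, again contradicting (3). So $k^*-1$ is an irregular element of $\mathcal B$. Starting from $k=N$, we find that $1,\dots,N^*$ all lie in $\mathcal B$. Hence $N^*\le N/2$.

\emph{The height obstruction.} Take $h\in S_\A$ such that $g=\gamma h\in V(\A)t^\lambda\cK$. Then $T'g=gT$, and $T$ has operator norm at most 1 at every place. Therefore
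\[
\hgt_g(e_{N^*})=\hgt_g(e_NT')\le\hgt_g(e_N)\le0 .
\]
Since $N^*\le N/2$, this contradicts Lemma \ref{height}.

So every index is regular, and (1) gives $T'=T$. Proposition \ref{reduce} completes the proof of Theorem \ref{thm2}. \qed

\section{Zeros, ratios and the logarithmic derivative}\label{apps}

\begin{lemma}\label{laurent}
Let $G$ be $U(N)$, $O(N)$, $SO(N)$ or $USp(N)$. If $f$ is a symmetric Laurent polynomial in the eigenvalues with all exponents in $[-D,D]$, then $\langle f\rangle_G=\int_Gf\dX$.
\end{lemma}

\begin{proof}
For $U(N)$, apply Theorem \ref{thm2} to the polynomials $f\det^D$ and $\det^D$. For $O(N)$ and $USp(N)$, multiply $f$ by $\det^{D'}=1$, where $D'\in\{D,D+1\}$ is even. For $SO(N)$, multiply also by $1+\det$ and use the case of $O(N)$. The resulting polynomials have degree at most $2D+2<n/2$ in each variable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
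Conjugacy classes in $U(N)$, $O(N)$ and $USp(N)$ are determined by their eigenvalues. So (i) follows from Lemma \ref{laurent} and the Stone--Weierstrass theorem. For $SO(N)$ the classes $\Theta_\pi$ and the function $f$ are understood up to conjugacy in $O(N)$.

For (ii), Poisson summation shows that $f_\phi$ is a symmetric Laurent polynomial with exponents in $[-D,D]$.

For (iii), the multiplicity of the eigenvalue 1 is at most $\sum_j\mathcal F_D(\theta_j)$, where
\[
\mathcal F_D(\theta)=\Big(\frac{\sin((D+1)\theta/2)}{(D+1)\sin(\theta/2)}\Big)^2 .
\]
By Lemma \ref{laurent}, this sum has the same average over the family as over $G$. The same is true of the multiplicity forced by the root number. Under Haar measure the unforced eigenangles have density $O(N)$, and a forced eigenvalue at $-1$ contributes $O(D^{-2})$. So the multiplicity in excess of the forced one has average $O(N/D)$. It is a non-negative integer, and (iii) follows.
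\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $x_1,\dots,x_N$ be the eigenvalues of $X$, and put $L=\lfloor D/(2K)\rfloor\ge n/(9K)$. Define
\[
\mathcal R_L(X)=\mathcal R(X)\prod_{k=1}^K\prod_{j=1}^N\big(1-(v_kx_j)^L\big)\big(1-(v_k'/x_j)^L\big).
\]
The new factors clear the denominators. So $\mathcal R_L$ is a symmetric Laurent polynomial with exponents in $[-KL,KL]$, and Lemma \ref{laurent} applies to both $\mathcal R_L$ and $|\mathcal R_L|^2$. Since $KNe^{-\gamma L}\le\eta\le1$, we have $|\mathcal R|\asymp|\mathcal R_L|$ and $\mathcal R-\mathcal R_L\ll\eta|\mathcal R_L|$ pointwise. By the Cauchy--Schwarz inequality, both $\langle\mathcal R\rangle_G$ and $\int_G\mathcal R\dX$ equal
\[
\int_G\mathcal R_L\dX+O\Big(\eta\Big(\int_G|\mathcal R_L|^2\dX\Big)^{1/2}\Big).
\]
Replacing $|\mathcal R_L|$ by $|\mathcal R|$ in the error term gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
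We have $\ell(X)=-\sum_{m\ge1}e^{-\alpha(m-1)}\tr X^m$. Let $\ell_L$ be the sum over $m\le L=\lfloor D/K\rfloor$. Uniformly in $X$,
\[
|\ell|,\ |\ell_L|\ll N/\alpha,\qquad |\ell-\ell_L|\ll(N/\alpha)\,e^{-\alpha L}.
\]
Lemma \ref{laurent} applies to $\ell_L^K$ and to $|\ell_L|^{2K}$. So both errors are $O_K\big((N/\alpha)^{2K}e^{-\alpha L}\big)$. For large $N$ we have $\alpha L\gg_KN^{\varepsilon/2}$, and the errors are $O(N^{-A})$. The last assertion follows from Theorem \ref{thmAS}, with $N=2M$ or $2M+1$.
\end{proof}

\end{document}
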